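\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,enumitem,tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\abs}[1]{|#1|}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\mult}{\operatorname{mult}}

\title{Ball packings of a symplectic ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The ball packing problem for an ellipsoid $E(a_{1},\dots,a_{n})$ of dimension at least six is solved for any number of balls whose capacities are at least $(n-1)/\sum a_{j}^{-1}$. Such balls pack the ellipsoid exactly when each of them fits and the four-dimensional balls with the same capacities pack $E(a_{n-1},a_{n})$. The constant $n-1$ is optimal. Infinitely many obstructions occur, in contrast with the case of a round target: four equal balls already produce an infinite staircase in every dimension.
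\end{abstract}

\maketitle

\section{Introduction}

\subsection{Packings by more than two balls}

For $0<a_{1}\le \dots\le a_{n}$, consider the open ellipsoid:
\begin{equation*}
  E(a_{1},\dots,a_{n})=\textstyle\set{z\in \C^{n}:\sum \pi \abs{z_{j}}^{2}/a_{j}<1},
\end{equation*}
and write $B^{2n}(r)=E(r,\dots,r)$. Finitely many domains \emph{pack} $U$ if their disjoint union embeds symplectically into $U$.

Alizadeh, Atallah and Cant \cite{AAC} proved that the spectral diameter of an ellipsoid is $\min\set{2a_{1},a_{n}}$, and that this number is also the largest total capacity of two balls which pack it. For a round target of dimension at least six, Siegel and Yao \cite{SY} conjectured that the volume and the two-ball inequality of \cite{Gro} are the only obstructions to packings by any number of balls. This is proved in the recent preprint \cite{OAI}.

We show that ellipsoids are much more rigid, and we determine all of their packings by large balls. Call $(p,q;m_{1},\dots,m_{k})$ an \emph{exceptional tuple} if $p,q\ge 1$ and $m_{i}\ge 0$ are integers with:
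\begin{equation}\label{eq:tuple}
  \textstyle\sum m_{i}=p+q\quad\text{and}\quad \sum m_{i}^{2}=pq+1.
\end{equation}

\begin{theorem}\label{theorem:main}
  Let $n\ge 3$, and let $r_{1}\ge \dots\ge r_{k}$ satisfy:
  \begin{equation}\label{eq:threshold}
    r_{k}\ge \frac{n-1}{a_{1}^{-1}+\dots+a_{n}^{-1}}.
  \end{equation}
  The following are equivalent:
  \begin{enumerate}[label=(\roman*)]
  \item\label{item:i} the balls $B^{2n}(r_{i})$ pack $E(a_{1},\dots,a_{n})$;
  \item\label{item:ii} $r_{1}\le a_{1}$, and the balls $B^{4}(r_{i})$ pack $E(a_{n-1},a_{n})$;
  \item\label{item:iii} $r_{1}\le a_{1}$, $\sum r_{i}^{n}\le a_{1}\cdots a_{n}$, and every exceptional tuple satisfies:
    \begin{equation}\label{eq:obstruction}
      \textstyle\sum m_{i}r_{i}\le \max\set{pa_{n-1},qa_{n}}.
    \end{equation}
  \end{enumerate}
\end{theorem}

The tuple $(1,1;1,1)$ gives the two-ball inequality $r_{1}+r_{2}\le a_{n}$, which is the one seen by the spectral diameter. No finite set of tuples is enough, even for four equal balls; see \S\ref{sec:intro-staircase}.

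\subsection{Outline of argument}

In \S\ref{sec:admissible} we introduce a condition on the capacities $r_{i}$, called \emph{admissibility}. It compares the weighted degree of a polynomial in two variables with its orders of vanishing at $k$ points of the hyperbola $xy=1$. Admissible capacities with $r_{1}\le a_{1}$ satisfy \ref{item:ii} by a theorem of McDuff, and \ref{item:ii} implies \ref{item:i} by a suspension construction. The work lies in the converse, which has three steps.

\begin{enumerate}
\item \emph{A plane curve}. The volume bound and \eqref{eq:threshold} force a certain blow-up of a weighted projective plane to have an ample anticanonical class. If admissibility fails, the worst failure therefore occurs on a single curve. This curve is a polynomial image of $\C$, and its degrees and multiplicities form an exceptional tuple violating \eqref{eq:obstruction}; see \S\ref{sec:surfaces}.
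\item \emph{A degree bound}. This tuple satisfies $(p+q-1)a_{n-2}<\sum m_{i}r_{i}$; see \S\ref{sec:degree}.
\item \emph{A rigid sphere}. We add $n-2$ coordinates of weight $p+q-1$. The curve then has normal bundle $\mathcal{O}(-1)^{n-1}$ and is the only effective cycle in its class. Its Gromov--Witten invariant is $1$, so that every packing obeys:
  \begin{equation*}
    \textstyle\sum m_{i}r_{i}\le \max\set{(p+q-1)a_{n-2},\ pa_{n-1},\ qa_{n}};
  \end{equation*}
  see \S\ref{sec:sphere}.
\end{enumerate}
Steps (1) and (2) contradict the inequality in (3). Hence the capacities in any packing are admissible.

\subsection{Infinite staircases in every dimension}
\label{sec:intro-staircase}

For equal balls the answer has a closed form. Given $k\ge 4$, define:
\begin{equation*}
  \beta_{0}=k,\qquad \beta_{j+1}=k-k/\beta_{j},\qquad \alpha_{j}=k/\beta_{j}.
\end{equation*}
The $\alpha_{j}$ increase and the $\beta_{j}$ decrease. Their limits $\alpha_{\infty}\le 2\le \beta_{\infty}$ are the roots of $t^{2}-kt+k$.

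\begin{theorem}\label{theorem:staircase}
  Let $n\ge 3$ and $k\ge 4$, and let $E=E(a_{1},\dots,a_{n})$ satisfy $\sum a_{j}^{-1}\ge n-1$. The following are equivalent:
  \begin{enumerate}[label=(\alph*)]
  \item\label{item:a} $k$ copies of $B^{2n}(1)$ pack $E$;
  \item\label{item:b} $E(1,\dots,1,k)$ embeds symplectically into $E$;
  \item\label{item:c} $a_{1}\ge 1$, and $a_{n-1}\ge \alpha_{j}$ and $a_{n}\ge \beta_{j}$ for some $j\in \set{0,1,\dots,\infty}$.
  \end{enumerate}
\end{theorem}

In particular, for $\alpha_{j}\le a<\alpha_{j+1}$, the least $b$ such that $k$ unit balls pack $E(1,\dots,1,a,b)$ is $\beta_{j}$. Figure \ref{fig:staircase} shows the case $k=4$.

\begin{figure}[h]
  \centering
  \begin{tikzpicture}[xscale=6,yscale=1.7]
    \draw[->] (0.92,1.8)--(2.1,1.8) node[right]{$a$};
    \draw[->] (0.92,1.8)--(0.92,4.3) node[above]{$b$};
    \draw[dotted,domain=1:2,samples=40] plot (\x,{4/\x});
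    \draw[dashed,domain=1.31:2,samples=40] plot (\x,{\x/(\x-1)});
    \draw[thick] (1,4.3)--(1,4)--(1.3333,4)--(1.3333,3)--(1.5,3)--(1.5,2.6667)--(1.6,2.6667)--(1.6,2.5)--(1.6667,2.5)--(1.6667,2.4)--(1.7143,2.4)--(1.7143,2.3333)--(1.75,2.3333)--(1.75,2.2857)--(1.7778,2.2857)--(1.7778,2.25);
    \node[below] at (1,1.8){$1$};
    \node[below] at (1.3333,1.8){$\frac43$};
    \node[below] at (1.5,1.8){$\frac32$};
    \node[below] at (1.6,1.8){$\frac85$};
    \node[below] at (2,1.8){$2$};
    \node[left] at (0.92,2){$2$};
    \node[left] at (0.92,3){$3$};
    \node[left] at (0.92,4){$4$};
  \end{tikzpicture}
  \caption{Four unit balls pack $E(1,\dots,1,a,b)$, $a<2$, exactly when $(a,b)$ lies on or above the staircase. Its corners alternate between $ab=4$ (dotted) and $a^{-1}+b^{-1}=1$ (dashed), and accumulate at $(2,2)$.}
  \label{fig:staircase}
\end{figure}

\subsection{Few balls and a three-ball capacity}

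When the number of balls is small, no assumption on their sizes is needed.

\begin{theorem}\label{theorem:few}
  Let $n\ge 3$, $k\le 2+a_{n}/a_{n-1}$, and $r_{1}\ge \dots\ge r_{k}>0$. The balls $B^{2n}(r_{i})$ pack $E(a_{1},\dots,a_{n})$ if and only if $r_{1}\le a_{1}$ and:
  \begin{equation}\label{eq:few}
    r_{1}+\dots+r_{l}\le \max\set{(l-1)a_{n-1},a_{n}}\quad\text{for }2\le l\le k.
  \end{equation}
\end{theorem}

The case $k=3$ applies to every ellipsoid. Averaging the three capacities preserves the inequalities, and we obtain the next case of the two-ball formula of \cite{AAC}.

\begin{corollary}
  For $n\ge 3$, the largest total capacity of three balls which pack $E(a_{1},\dots,a_{n})$ is $\min\set{3a_{1},\ 3a_{n}/2,\ \max\set{2a_{n-1},a_{n}}}$.
\end{corollary}

\subsection{On the size threshold}

The reduction to dimension four stops at the threshold \eqref{eq:threshold}.

\begin{prop}\label{prop:sharp}
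  For every $n\ge 3$, the implication \ref{item:i}$\implies$\ref{item:ii} becomes false if the numerator $n-1$ in \eqref{eq:threshold} is replaced by a smaller constant.
\end{prop}

We do not solve the packing problem for many balls below the threshold. We also prove nothing new about the spectral norm itself, and we do not know whether the inequalities \eqref{eq:obstruction} with $p+q\ge 3$ can be derived from spectral invariants.

\subsection{Comparison with earlier work}

Obstructing packings by spheres in a blow-up goes back to \cite{Gro,MP}. In dimension four, packings of an ellipsoid are decided by the criterion of \cite{McD}, which builds on \cite{MP,Bir,Hut}. The new content of Theorem \ref{theorem:main} is that the four-dimensional conditions remain necessary in higher dimensions. Our constructions use only \cite{McD} and the suspension of \cite{BH}; the results of \cite{OAI} are not used.

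The first infinite staircase is that of \cite{MSc}. Four-dimensional obstructions are known to survive products with $\C^{N}$ in many cases \cite{HK,CGH,MSi}, and products with a closed surface \cite{SY}. Two ideas are borrowed from \cite{HK,CGH,MSi}. The first is that a curve with a single end can keep its index in higher dimensions. The second, from \cite{MSi}, is to look for such curves in rational surfaces with an anticanonical cycle, as studied in \cite{GHK}. In those papers the single end is on the domain. Here it is on the target, and the added directions are bounded.

\section{Proofs}

Throughout, $r=(r_{1},\dots,r_{k})$ satisfies $r_{1}\ge \dots\ge r_{k}>0$. For an exceptional tuple we abbreviate $m=p+q$. We also set:
\begin{equation*}
  \kappa(t)=t+2+t^{-1}.
\end{equation*}
On $[1,\infty)$ this function is increasing and its derivative is less than $1$.

\subsection{Admissible capacities}
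\label{sec:admissible}

Fix distinct numbers $x_{1},\dots,x_{k}\in \C^{*}$, and let $P_{i}=(x_{i},x_{i}^{-1})\in \C^{2}$. For $a,b>0$ and a non-zero $f\in \C[x,y]$, let $\deg_{a,b}f$ be the maximum of $ua+vb$ over the monomials $x^{u}y^{v}$ of $f$. Say that $r$ is \emph{$(a,b)$-admissible} if:
\begin{equation*}
  \textstyle\sum r_{i}\mult_{P_{i}}f\le \deg_{a,b}f\quad\text{for every }f\ne 0.
\end{equation*}
Admissibility is preserved when $a$ or $b$ is increased.

Let $N_{0}(a,b)\le N_{1}(a,b)\le \dots$ list the numbers $ua+vb$, for integers $u,v\ge 0$, with repetitions. For two sequences let $(N\# N')_{l}=\max_{i+j=l}(N_{i}+N'_{j})$.

\begin{theorem}[{\cite[Proposition 3.5]{McD}}]\label{theorem:mcduff}
  Finitely many ellipsoids $E(u_{i},v_{i})$ pack $E(a,b)$ if and only if $\#_{i}N(u_{i},v_{i})\le N(a,b)$ termwise.
\end{theorem}

For the balls $B^{4}(r_{i})$, the $l$th term on the left is the maximum of $\sum \mu_{i}r_{i}$ over integers $\mu_{i}\ge 0$ with $\sum \mu_{i}(\mu_{i}+1)/2\le l$. For $k$ unit balls the sequence equals $N(1,k)$; see \cite[\S2]{McD}.

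\begin{lemma}\label{lemma:admissible}
  If $r$ is $(a,b)$-admissible, then the balls $B^{4}(r_{i})$ pack $E(a,b)$, and $\sum m_{i}r_{i}\le \max\set{pa,qb}$ for every exceptional tuple.
\end{lemma}
\begin{proof}
  Vanishing to order $\mu$ at a point imposes $\mu(\mu+1)/2$ linear conditions. Suppose $\sum \mu_{i}(\mu_{i}+1)/2\le l$. The span of the $l+1$ monomials of least degree then contains some $f\ne 0$ with $\mult_{P_{i}}f\ge \mu_{i}$ for all $i$. Thus $\sum \mu_{i}r_{i}\le \deg_{a,b}f\le N_{l}(a,b)$, and Theorem \ref{theorem:mcduff} applies.

  For an exceptional tuple, $\sum m_{i}(m_{i}+1)/2=(p+1)(q+1)/2$. The triangle with vertices $(0,0),(p,0),(0,q)$ has more lattice points than this. Hence some $f\ne 0$ with exponents in the triangle has $\mult_{P_{i}}f\ge m_{i}$ for all $i$, and $\deg_{a,b}f\le \max\set{pa,qb}$.
\end{proof}

\subsection{Suspension}

The following construction is due to Buse and Hind \cite{BH}. We give the proof because our domains are disconnected. In this lemma the axes need not be ordered.

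\begin{lemma}\label{lemma:suspension}
  If the ellipsoids $E(u_{i},v_{i})$ pack $E(a,b)$, then the ellipsoids $E(c_{1},\dots,c_{N},u_{i},v_{i})$ pack $E(c_{1},\dots,c_{N},a,b)$, for all $c_{j}>0$.
\end{lemma}
\begin{proof}
  Let $\varphi_{i}$ be the given embeddings. For $\tau>0$ and $z\in \sqrt{\tau}E(u_{i},v_{i})$, put $g_{i}(\tau,z)=\sqrt{\tau}\varphi_{i}(z/\sqrt{\tau})$. The closed form $g_{i}^{*}\omega-\omega$ vanishes on each slice where $\tau$ is constant, and the slices are convex. It therefore equals $\d\tau\wedge \d h_{i}$ for a smooth function $h_{i}(\tau,z)$.

  For $w\in \C^{N}$ set $\tau=1-\sum \pi\abs{w_{j}}^{2}/c_{j}$, and define:
  \begin{equation*}
    F_{i}(w,z)=\big((e^{2\pi \sqrt{-1}\,h_{i}(\tau,z)/c_{j}}w_{j})_{j},\ g_{i}(\tau,z)\big).
  \end{equation*}
  The first component pulls the symplectic form of $\C^{N}$ back to itself minus $\d\tau\wedge \d h_{i}$, so $F_{i}$ is symplectic. Each $F_{i}$ preserves $\tau$. For fixed $\tau$, the maps $g_{i}(\tau,\cdot)$ are embeddings into $\sqrt{\tau}E(a,b)$ with disjoint images. Hence the $F_{i}$ form the required packing.
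\end{proof}

\subsection{Blow-ups of weighted projective planes}
\label{sec:surfaces}

\subsubsection{Intersection numbers}

For coprime positive integers $d,e$, compactify $\C^{2}$ to the weighted projective plane $\PP(1,d,e)$, where $x$ has weight $d$ and $y$ has weight $e$. Let $X(d,e)$ be its blow-up at $P_{1},\dots,P_{k}$. This is a projective surface with quotient singularities. The curve at infinity $H$ and the exceptional curves $E_{i}$ form a basis for its numerical classes, and $H^{2}=1/de$.

Every other irreducible curve is the proper transform $C_{f}$ of $\set{f=0}$, for an irreducible polynomial $f$. Its class is $(\deg_{d,e}f)H-\sum m_{i}E_{i}$, where $m_{i}=\mult_{P_{i}}f$. If $(a,b)=t(d,e)$ with $t>0$, and $L=tde\,H-\sum r_{i}E_{i}$, then:
\begin{equation}\label{eq:intersections}
  C_{f}^{2}=\frac{(\deg_{a,b}f)^{2}}{ab}-\sum m_{i}^{2},\qquad L\cdot C_{f}=\deg_{a,b}f-\sum m_{i}r_{i}.
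\end{equation}
The class $L$ is positive on $H$ and on each $E_{i}$. Thus $r$ is $(a,b)$-admissible if and only if $L$ is nef, i.e., non-negative on all curves.

The hyperbola $Q=C_{xy-1}$ has class $(d+e)H-\sum E_{i}$, so:
\begin{equation}\label{eq:hyperbola}
  -K_{X(d,e)}=H+Q,\qquad Q^{2}=\kappa(e/d)-k.
\end{equation}

\subsubsection{Negative curves}

Call an irreducible polynomial $f$ \emph{exceptional} of type $(p,q;m_{1},\dots,m_{k})$ if the following hold:
\begin{enumerate}[label=(E\arabic*)]
\item\label{item:E1} the tuple is exceptional, $\gcd(p,q)=1$, and $m_{i}=\mult_{P_{i}}f\le q$;
\item\label{item:E2} $\deg_{a,b}f=\max\set{pa,qb}$ for all $a,b>0$;
\item\label{item:E3} $C_{f}\subset X(q,p)$ is a smooth rational curve which meets $H$ only in its open torus orbit.
\end{enumerate}
In this case $C_{f}$ lies in the smooth locus of $X(q,p)$, where it satisfies $H\cdot C_{f}=1$ and $C_{f}^{2}=pq-\sum m_{i}^{2}=-1$.

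\begin{lemma}\label{lemma:negative}
  Suppose that $\kappa(e/d)\ge k$, and that $C_{f}^{2}<0$ in $X(d,e)$. Then $f$ is exceptional, or $\set{f=0}$ is a horizontal or vertical line.
\end{lemma}
\begin{proof}
  The fan of $\PP(1,d,e)$ has rays $(1,0)$, $(0,1)$ and $(-d,-e)$. Insert the rays $(-1,1)$ and $(1,-1)$, and then subdivide the two cones adjacent to $(-d,-e)$ until the fan is smooth. Let $S$ be the resulting toric surface, blown up at the $P_{i}$. It maps birationally onto $X(d,e)$. Its curve at infinity is a union $D$ of toric divisors $D_{v}$, and each of their rays satisfies $v_{1}+v_{2}\le 0$.

  The function $xy/(xy-1)$ has order zero along every such $D_{v}$. Therefore the form:
  \begin{equation*}
    \frac{\d x\wedge \d y}{xy-1}=\frac{xy}{xy-1}\cdot \frac{\d x}{x}\wedge \frac{\d y}{y}
  \end{equation*}
  has simple poles along $D$ and along the proper transform $Q_{S}$ of the hyperbola. It has no other zeros or poles on $S$, because the $P_{i}$ are smooth points of the hyperbola. Thus $-K_{S}=D+Q_{S}$.

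  Let $C\subset S$ be the proper transform of $C_{f}$. Then $C^{2}\le C_{f}^{2}<0$ and $C\cdot D\ge 1$. By \eqref{eq:hyperbola} we have $C\ne Q_{S}$, so $C\cdot Q_{S}\ge 0$. The adjunction formula gives:
  \begin{equation*}
    2p_{a}(C)-2=C^{2}-C\cdot D-C\cdot Q_{S}\le -2.
  \end{equation*}
  Hence $C$ is smooth and rational, with $C^{2}=-1$, $C\cdot D=1$ and $C\cdot Q_{S}=0$.

  It follows that $C\setminus D\cong \C$, and that $x$ and $y$ restrict to polynomials on it. If either is constant, then $\set{f=0}$ is a vertical or horizontal line. Otherwise let $q\ge 1$ be the degree of $x$ and $p\ge 1$ the degree of $y$.

  The curve $C$ meets exactly one $D_{v}$, transversally and in one point. Both $x$ and $y$ have poles there. One of them is regular at each point where $D$ meets a coordinate axis, so the point lies in the open orbit of $D_{v}$. Consequently $v=(-q,-p)$, and $\gcd(p,q)=1$.

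  On $S\setminus D$, the divisor of $xy-1$ is $Q_{S}+\sum E_{i}$, and $x-x_{i}$ vanishes on $E_{i}$. Restricting both functions to $C$ gives $p+q=\sum m_{i}$ and $m_{i}\le q$.

  Next, $C$ meets the open orbit of $D_{v}$ once. The terms of $f$ with the largest $\deg_{q,p}$ therefore add up to a monomial times $cx^{p}+c'y^{q}$, with $cc'\ne 0$. Intersecting with generic horizontal and vertical lines shows that $f$ has degree $p$ in $x$ and degree $q$ in $y$. So the monomial is $1$, and \ref{item:E2} follows.

  Finally, the union of $S\setminus D$ with the open orbit of $D_{v}$ contains $C$, and it is also an open subset of $X(q,p)$. This proves \ref{item:E3}. Computing $C^{2}=-1$ in $X(q,p)$ gives $pq-\sum m_{i}^{2}=-1$, which completes \ref{item:E1}.
\end{proof}

\subsubsection{The worst failure of admissibility}

\begin{prop}\label{prop:wall}
  Let $r_{1}\le a\le b$ and $2\le k\le \kappa(b/a)$. Suppose that $r$ is not $(a,b)$-admissible. Then there is an exceptional polynomial such that, writing $A=\sum m_{i}r_{i}$:
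  \begin{enumerate}[label=(W\arabic*)]
  \item\label{item:W1} $A>\max\set{pa,qb}$;
  \item\label{item:W2} $r$ is $(A/p,A/q)$-admissible;
  \item\label{item:W3} $b/a<p/q+1/q^{2}$.
  \end{enumerate}
\end{prop}
\begin{proof}
  A single polynomial witnesses the failure of admissibility, by a strict inequality. We may therefore increase $b$ slightly, keeping the hypotheses, so that $b/a=e/d$ is rational. The conclusions for the larger $b$ imply those for the original one. Let $X=X(d,e)$.

  By \eqref{eq:hyperbola} the irreducible curve $Q$ has $Q^{2}\ge 0$, so it is nef. The class $H$ is nef, it has $H^{2}>0$, and it is positive on all irreducible curves except the $E_{i}$. Since $Q\cdot E_{i}=1$, the Nakai--Moishezon criterion shows that $-K_{X}=H+Q$ is ample. Quotient singularities are klt, so the cone theorem \cite[Theorem 3.7]{KM} applies. It says that the closed cone of curves of $X$ is polyhedral, and that each extremal ray is spanned by an irreducible curve.

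  These curves have negative square. Indeed, the cone of curves has dimension $k+1\ge 3$, and it contains the round cone $\set{Z:Z^{2}\ge 0,\ Z\cdot H\ge 0}$. Each extremal ray lies on at least two facets, whereas a non-zero point of the round cone lies on at most one of its supporting hyperplanes.

  Thus each extremal ray is spanned by some $E_{i}$ or by some $C_{f}$ with $C_{f}^{2}<0$. Let $\lambda$ be the maximum of $\sum r_{i}\mult_{P_{i}}f/\deg_{a,b}f$ over these finitely many $f$. Nefness can be tested on extremal rays. By \eqref{eq:intersections}, we conclude that $\lambda>1$ and that $r$ is $(\lambda a,\lambda b)$-admissible.

  Choose $f$ attaining the maximum. A horizontal or vertical line contains at most one $P_{i}$, so its ratio is at most $r_{1}/a\le 1$. By Lemma \ref{lemma:negative}, $f$ is exceptional. Now $A=\lambda\max\set{pa,qb}$. This gives \ref{item:W1}. It also gives $A/p\ge \lambda a$ and $A/q\ge \lambda b$, and hence \ref{item:W2}. Lastly, $C_{f}^{2}<0$ and \eqref{eq:intersections} imply $(qb)^{2}<ab(pq+1)$, which is \ref{item:W3}.
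\end{proof}

\subsection{A rigid sphere in dimension $2n$}
\label{sec:sphere}

We use two standard facts. The first concerns the genus zero Gromov--Witten invariants of a closed symplectic manifold \cite{FO,LT}. They are unchanged by deformations of the symplectic form. If the stable maps in a class consist of one regular embedded sphere, then the invariant of the class is non-zero. A non-zero class with a non-zero invariant has positive area.

The second concerns $k$ disjoint closed balls of capacities $s_{i}$ in a closed connected K\"ahler manifold $Z$. The symplectic blow-up along these balls is deformation equivalent to a K\"ahler blow-up of $Z$ at any $k$ points. The equivalence respects the splitting of $H_{2}$ into $H_{2}(Z)$ and the classes of lines in the exceptional divisors. In the symplectic blow-up these lines have areas $s_{i}$, and classes from $H_{2}(Z)$ keep their areas; see \cite{MP} or \cite[\S2]{SY}.

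\begin{prop}\label{prop:sphere}
  Let $n\ge 3$, let $f$ be exceptional of type $(p,q;m_{1},\dots,m_{k})$, and put $A=\sum m_{i}r_{i}$. Suppose that $r$ is $(A/p,A/q)$-admissible and that $(m-1)r_{1}<A$. If the balls $B^{2n}(r_{i})$ pack $E(a_{1},\dots,a_{n})$, then:
  \begin{equation*}
    A\le \max\set{(m-1)a_{n-2},\ pa_{n-1},\ qa_{n}}.
  \end{equation*}
\end{prop}

The proof occupies the rest of this subsection.

\subsubsection{The normal bundle}

Give the coordinates $(w_{1},\dots,w_{n-2},y,x)$ of $\C^{n}$ the weights $(m-1,\dots,m-1,p,q)$. Compactify to:
\begin{equation*}
  \PP=\PP(1,m-1,\dots,m-1,p,q),
\end{equation*}
and let $Y$ be the blow-up of $\PP$ at the $k$ points where $w=0$ and $(x,y)=P_{i}$. We again write $H$ for the divisor at infinity and $E_{i}$ for the exceptional divisors. The proper transform $W_{j}$ of $\set{w_{j}=0}$ has class $(m-1)H-\sum E_{i}$. The intersection of all the $W_{j}$ is the surface $X=X(q,p)$, on which $H$ and $E_{i}$ restrict to the classes with the same names.

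Let $\Gamma=C_{f}\subset X\subset Y$. At its point at infinity, the homogeneous coordinates $x$ and $y$ are both non-zero, by \ref{item:E3}. Since $\gcd(p,q)=1$, this is a smooth point of $Y$. So $Y$ is smooth near $\Gamma$, and the $W_{j}$ meet transversally there.

We have $\Gamma^{2}=-1$ in $X$, and $W_{j}\cdot \Gamma=(m-1)-\sum m_{i}=-1$. The normal bundle of $\Gamma$ in $Y$ is thus an extension of $\mathcal{O}(-1)^{n-2}$ by $\mathcal{O}(-1)$. Its $H^{0}$ and $H^{1}$ vanish, so $\Gamma$ is a regular sphere of index zero.

\subsubsection{Uniqueness}

We claim that $\Gamma$ is the only effective $1$-cycle on $Y$ in its numerical class. Consider $L=AH-\sum r_{i}E_{i}$. Then $L\cdot \Gamma=0$, and $L$ is nef on $X$ because $r$ is $(A/p,A/q)$-admissible.

Let $\Gamma'$ be an irreducible curve not contained in $X$. If it lies in some $E_{i}$, then $L\cdot \Gamma'$ is $r_{i}$ times its degree, which is positive. Otherwise $H\cdot \Gamma'>0$ and $E_{i}\cdot \Gamma'\ge 0$ for all $i$, and there is a $j$ with $\Gamma'\not\subset W_{j}$. The identity:
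\begin{equation*}
  \textstyle L=r_{1}W_{j}+(A-(m-1)r_{1})H+\sum (r_{1}-r_{i})E_{i}
\end{equation*}
then shows that $L\cdot \Gamma'>0$ in this case too.

An effective cycle $\gamma$ numerically equivalent to $\Gamma$ has $L\cdot \gamma=0$, so it is supported in $X$. The classes $H,E_{i}$ span the numerical classes of $X$, so $\gamma$ and $\Gamma$ are also equivalent in $X$. There $\gamma\cdot \Gamma=-1$, which forces $\Gamma$ to be a component of $\gamma$. The effective cycle $\gamma-\Gamma$ is numerically trivial, and hence zero. This proves the claim.

\subsubsection{A smooth model}

Let $\rho:Z\to \PP$ be a projective toric resolution which is an isomorphism over the smooth locus \cite[Theorem 11.1.9]{CLS}. Let $\tilde{Z}$ be the blow-up of $Z$ at the same $k$ points. The map $\tilde{Z}\to Y$ is an isomorphism near $\Gamma$, so we may regard $\Gamma$ as a sphere in $\tilde{Z}$.

An effective cycle on $\tilde{Z}$ homologous to $\Gamma$ pushes forward to $\Gamma$, by the claim. It therefore contains $\Gamma$, and the remainder is effective and null-homologous, hence zero. Thus $\Gamma$ is the only genus zero stable map without marked points in its class. The Gromov--Witten invariant of $[\Gamma]$ is non-zero.

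\subsubsection{The area inequality}

Let $A'=\max\set{(m-1)a_{n-2},pa_{n-1},qa_{n}}$. The moment polytope of $A'H$ is:
\begin{equation*}
  \Delta=\set{u\in \mathbb{R}_{\ge 0}^{n}:(m-1)(u_{1}+\dots+u_{n-2})+pu_{n-1}+qu_{n}\le A'}.
\end{equation*}
Let $\mu(z)=(\pi\abs{z_{1}}^{2},\dots,\pi\abs{z_{n}}^{2})$ and fix $\delta\in (0,1)$. Restrict the packing to the closed balls of capacities $(1-\delta)r_{i}$. The image is a compact subset of the ellipsoid. By the choice of $A'$, it lies in $\mu^{-1}(\theta\Delta)$ for some $\theta<1$.

Choose a toric divisor $F$ on $Z$, supported on the exceptional locus of $\rho$, with $-F$ relatively ample. For small $\epsilon>0$ the class $A'\rho^{*}H-\epsilon F$ contains a toric K\"ahler form. Its polytope has the coordinate hyperplanes among its facets. Each remaining defining inequality is an $O(\epsilon)$ perturbation of one which holds on $\Delta$ and holds strictly at the origin. For small $\epsilon$ these remaining inequalities are therefore strict on $\theta\Delta$. By Delzant's description of toric manifolds, $\mu^{-1}(\theta\Delta)$ embeds symplectically into $Z$.

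Blow up $Z$ along the resulting $k$ balls. The outcome is deformation equivalent to $\tilde{Z}$, so $[\Gamma]$ has positive area in it. Since $H\cdot \Gamma=1$, $F\cdot \Gamma=0$ and $E_{i}\cdot \Gamma=m_{i}$, this area is $A'-(1-\delta)A$. Letting $\delta\to 0$ proves Proposition \ref{prop:sphere}.\hfill$\square$

\subsection{The degree bound}
\label{sec:degree}

This subsection contains the only use of \eqref{eq:threshold}. We write $a=a_{n-1}$, $b=a_{n}$ and $\kappa=\kappa(b/a)$.

\begin{lemma}\label{lemma:degree}
  Suppose that $k\ge 2$, that \eqref{eq:threshold} holds, and that:
  \begin{equation}\label{eq:classical}
    r_{1}\le a_{1},\qquad r_{1}+r_{2}\le b,\qquad \textstyle\sum r_{i}^{n}\le a_{1}\cdots a_{n}.
  \end{equation}
  Then $\kappa\ge k$. Moreover, the type of any exceptional polynomial obeying \ref{item:W1} and \ref{item:W3} satisfies $(m-1)a_{n-2}<A$.
\end{lemma}
\begin{proof}
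  Rescale so that $\sum a_{j}^{-1}=n-1$. Then $1\le r_{k}\le r_{1}\le a_{1}$ and $b\ge 2$. Put:
  \begin{equation*}
    \eta=\sum_{j\le n-2}(1-a_{j}^{-1})=a^{-1}+b^{-1}-1\in [0,1/2].
  \end{equation*}
  The summands are non-negative, so $\prod_{j\le n-2}a_{j}^{-1}\ge 1-\eta$. The volume bound then gives $k\le ab/(1-\eta)$. Since $\kappa=ab(1+\eta)^{2}$, we obtain:
  \begin{equation}\label{eq:slack}
    \kappa-k\ge k\,g(\eta),\quad\text{where }g(\eta)=\eta-\eta^{2}-\eta^{3}\ge 0.
  \end{equation}
  This proves the first assertion.

  If $q=1$, then $(m-1)a_{n-2}=pa_{n-2}\le pa<A$. Suppose from now on that $q\ge 2$. It is enough to prove $\eta<1/m$, since then $1-a_{n-2}^{-1}<1/m$ and $(m-1)a_{n-2}<m\le A$.

  From $b/a\ge 1$ and \ref{item:W3} we get $p\ge q$, and so $p>q$ by coprimality. Hence $m\ge 5$ if $q=2$, and $m\ge 7$ if $q\ge 3$. Assume for a contradiction that $\eta\ge 1/m$. The function $g$ is concave and $g(1/2)=1/8$, so:
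  \begin{equation}\label{eq:lower}
    m\,g(\eta)\ge \min\Big\{1-\frac{1}{m}-\frac{1}{m^{2}},\ \frac{m}{8}\Big\}\ge
    \begin{cases}
      5/8&\text{if }q=2,\\
      41/49&\text{if }q\ge 3.
    \end{cases}
  \end{equation}
  In the other direction, \ref{item:W3} implies:
  \begin{equation}\label{eq:upper}
    \kappa<\kappa(p/q)+\frac{1}{q^{2}}=\frac{m^{2}}{pq}+\frac{1}{q^{2}}.
  \end{equation}

  \emph{The case $q\ge 3$.} The Cauchy--Schwarz inequality and \eqref{eq:tuple} give $m^{2}\le k(pq+1)$. With \eqref{eq:slack} and \eqref{eq:upper}, this yields $g(\eta)<1/(pq)+1/(kq^{2})$. Using the same bound on $1/k$ once more:
  \begin{equation*}
    m\,g(\eta)<\frac{1}{p}+\frac{1}{q}+\frac{pq+1}{mq^{2}}.
  \end{equation*}
  For $q\ge 4$ the right side is less than $1/p+2/q\le 7/10$. For $q=3$ it equals $2/3+(p+27)/(9p(p+3))$, which is at most $199/252$ because $p\ge 4$. Both bounds are less than $41/49$, contradicting \eqref{eq:lower}.

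  \emph{The case $q=2$.} Here $m_{i}\le 2$ by \ref{item:E1}, and $\sum m_{i}(2-m_{i})=3$ by \eqref{eq:tuple}. So three of the $m_{i}$ equal $1$, and $(m-3)/2$ of them equal $2$. Thus $k\ge (p+5)/2$, and \eqref{eq:upper} gives $\kappa-k<2/p-1/4$. By \eqref{eq:slack}:
  \begin{equation*}
    m\,g(\eta)<\frac{2(p+2)}{p+5}\Big(\frac{2}{p}-\frac{1}{4}\Big).
  \end{equation*}
  The right side is $25/48$ for $p=3$, and is less than $3/10$ for $p\ge 5$. This again contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:main}}

For $k=1$ there are no exceptional tuples, and the statement is the non-squeezing theorem \cite{Gro}. Let $k\ge 2$ and $(a,b)=(a_{n-1},a_{n})$. We show that each of \ref{item:i}, \ref{item:ii} and \ref{item:iii} is equivalent to:
\begin{equation}\label{eq:star}
  r_{1}\le a_{1}\text{ and $r$ is $(a,b)$-admissible}.
\end{equation}

By Lemma \ref{lemma:admissible}, \eqref{eq:star} implies \ref{item:ii} and the inequalities \eqref{eq:obstruction}. When $r_{1}\le a_{1}$ we have $B^{2n}(r_{i})\subset E(a_{1},\dots,a_{n-2},r_{i},r_{i})$, so \ref{item:ii} implies \ref{item:i} by Lemma \ref{lemma:suspension}. A packing obeys the volume bound, so \eqref{eq:star} also implies \ref{item:iii}. None of this uses \eqref{eq:threshold}.

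Conversely, suppose that \ref{item:i} or \ref{item:iii} holds. Then so does \eqref{eq:classical}. In case \ref{item:i}, this follows from non-squeezing, the two-ball theorem in $B^{2n}(b)$ \cite[0.3.B]{Gro}, and volume. In case \ref{item:iii}, use the tuple $(1,1;1,1,0,\dots,0)$. Lemma \ref{lemma:degree} gives $\kappa(b/a)\ge k$.

If $r$ were not $(a,b)$-admissible, Proposition \ref{prop:wall} would provide an exceptional polynomial. In case \ref{item:iii}, \ref{item:W1} contradicts \eqref{eq:obstruction}. In case \ref{item:i}, Lemma \ref{lemma:degree} gives $(m-1)r_{1}\le (m-1)a_{n-2}<A$. By \ref{item:W2}, Proposition \ref{prop:sphere} applies, and:
\begin{equation}\label{eq:contradiction}
  A\le \max\set{(m-1)a_{n-2},pa,qb}<A.
\end{equation}
This contradiction proves \eqref{eq:star}.\hfill$\square$

\subsection{Packings by few balls}

After eliminating $p=\sum m_{i}-q$, the equations \eqref{eq:tuple} become:
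\begin{equation}\label{eq:tits}
  \textstyle q^{2}-\sum m_{i}(q-m_{i})=1.
\end{equation}

\begin{lemma}\label{lemma:slope}
  Let $q\ge 1$ and $m_{1},\dots,m_{k}$ be integers satisfying \eqref{eq:tits}. If $\sum m_{i}\ge (k-1)q$, then $q=1$ and every $m_{i}$ is $0$ or $1$.
\end{lemma}
\begin{proof}
  Put $l_{i}=q-m_{i}$, so that $\sum l_{i}\le q$ and $q(q-\sum l_{i})+\sum l_{i}^{2}=1$. If $\sum l_{i}<q$, then $q=1$ and all $l_{i}$ vanish. If $\sum l_{i}=q$, then one $l_{i}$ equals $1$, the others vanish, and $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:few}]
  By non-squeezing we may assume $k\ge 2$ and $r_{1}\le a_{1}$. Let $(a,b)=(a_{n-1},a_{n})$. The inequalities \eqref{eq:few} are the cases of \eqref{eq:obstruction} given by the tuples $(l-1,1;1,\dots,1,0,\dots,0)$ with $l$ ones. If $r$ is $(a,b)$-admissible, then both the packing and \eqref{eq:few} follow as in the preceding proof. We show that both fail otherwise.

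  Since $k\le 2+b/a<\kappa(b/a)$, Proposition \ref{prop:wall} applies. By \ref{item:W3} we have $m/q>k-1-1/q^{2}$, and so $m\ge (k-1)q$. Lemma \ref{lemma:slope} gives $q=1$ and $m_{i}\in \set{0,1}$. Then \ref{item:W1} violates \eqref{eq:few} for $l=m$. Moreover $(m-1)r_{1}\le (m-1)a_{n-2}\le pa<A$, so a packing would lead to \eqref{eq:contradiction}.
\end{proof}

\subsection{The staircases}

The left side of \eqref{eq:tits} is the Tits form of the quiver with $k$ arrows into a central vertex. The map in the next proof is its Coxeter transformation \cite{BGP}. Call $\sum m_{i}/q$ the \emph{slope} of a solution of \eqref{eq:tits}, and set $\beta_{-1}=\infty$. The recursion in \S\ref{sec:intro-staircase} gives:
\begin{equation}\label{eq:corner}
  \alpha_{j+1}^{-1}+\beta_{j}^{-1}=1\quad\text{for }-1\le j\le \infty.
\end{equation}

\begin{lemma}\label{lemma:slopes}
  For $k\ge 4$, the slopes of exceptional tuples which exceed $\beta_{\infty}$ are exactly $\beta_{0},\beta_{1},\beta_{2},\dots$.
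\end{lemma}
\begin{proof}
  Equation \eqref{eq:tits} is preserved by the involution $q\mapsto p=\sum m_{i}-q$, and by the involution which replaces every $m_{i}$ by $q-m_{i}$. Their composition:
  \begin{equation*}
    \Phi(q;m_{1},\dots,m_{k})=(p;p-m_{1},\dots,p-m_{k})
  \end{equation*}
  is a bijection of the set of integer solutions. It acts on slopes by the M\"obius map $T(t)=k-t/(t-1)$. This map is increasing on $(1,\infty]$, and $T(\beta_{j})=\beta_{j+2}$ for $j\ge -1$.

  The tuples $(k-1,1;1,\dots,1)$ and $(k-2,1;1,\dots,1,0)$ have slopes $\beta_{0}$ and $\beta_{1}$. An exceptional tuple of slope $\beta_{j}>2$ has $q<p$, so $m_{i}\le p$ by \eqref{eq:tuple}. Its image under $\Phi$ therefore has non-negative entries and slope $\beta_{j+2}>2$, and it is again an exceptional tuple. Thus every $\beta_{j}$ occurs.

  Suppose a slope lies in an interval $(\beta_{j},\beta_{j-1})$ with $j\ge 0$. Applying $\Phi^{-1}$ repeatedly gives an integer solution whose slope lies in $(k,\infty)$ or in $(k-1,k)$. After a change of overall sign it has $q\ge 1$. This contradicts Lemma \ref{lemma:slope}.
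\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:staircase}]
  The hypothesis on $E$ is \eqref{eq:threshold} for unit balls. Write $(a,b)=(a_{n-1},a_{n})$. For unit balls and a tuple of slope $t$, inequality \eqref{eq:obstruction} reads:
  \begin{equation}\label{eq:either}
    a^{-1}+t^{-1}\le 1\quad\text{or}\quad b\ge t.
  \end{equation}

  Assume \ref{item:a}. By Theorem \ref{theorem:main}, we have $a_{1}\ge 1$ and $ab\ge k$, and \eqref{eq:either} holds for $t=\beta_{0},\beta_{1},\dots$. If $\alpha_{j}\le a<\alpha_{j+1}$, then \eqref{eq:corner} and \eqref{eq:either} give $b\ge \beta_{j}$. Since $\alpha_{0}=1$, the only other case is $a\ge \alpha_{\infty}$. The hypothesis on $E$ gives $a^{-1}+b^{-1}\ge 1$, so $a\le 2$ and $k\le ab\le a^{2}/(a-1)$. The last function is strictly decreasing on $(1,2]$ and equals $k$ at $\alpha_{\infty}$. Hence $a=\alpha_{\infty}$ and $b\ge \beta_{\infty}$. This proves \ref{item:c}.

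  Now consider $E_{j}=E(1,\dots,1,\alpha_{j},\beta_{j})$, for $0\le j\le \infty$. By \eqref{eq:corner}, unit balls satisfy \eqref{eq:threshold} for this target, and $k$ of them have exactly its volume. A tuple violating \eqref{eq:either} for $E_{j}$ would have slope in $(\beta_{j},\beta_{j-1})$, an interval which is empty for $j=\infty$. Lemma \ref{lemma:slopes} rules this out. By Theorem \ref{theorem:main}, $k$ unit balls pack $E_{j}$, and $k$ copies of $B^{4}(1)$ pack $E(\alpha_{j},\beta_{j})$.

  The case $j=0$ shows that \ref{item:b} implies \ref{item:a}. The sequence of $k$ copies of $B^{4}(1)$ is $N(1,k)$, so Theorem \ref{theorem:mcduff} gives an embedding:
  \begin{equation}\label{eq:ellipsoid}
    E(1,k)\to E(\alpha_{j},\beta_{j}).
  \end{equation}
  Lemma \ref{lemma:suspension} turns it into an embedding of $E(1,\dots,1,k)$ into $E_{j}$. Condition \ref{item:c} says that $E_{j}\subset E$ for some $j$, so it implies \ref{item:b}.
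\end{proof}

\subsection{Proof of Proposition \ref{prop:sharp}}

Let $k\ge 5$. By Theorem \ref{theorem:staircase} with $j=1$, the ellipsoid $E(1,\dots,1,\frac{k}{k-1},k-1)$ is packed by $k$ unit balls. The embedding \eqref{eq:ellipsoid}, with $j=1$ and with $k-1$ in place of $k$, sends $E(1,k-1)$ into $E(\frac{k-1}{k-2},k-2)$. Suspending it along the remaining axes shows that $k$ unit balls pack:
\begin{equation*}
  \textstyle E\big(1,\dots,1,\frac{k}{k-1},\frac{k-1}{k-2},k-2\big).
\end{equation*}
For this ellipsoid $a_{n-1}a_{n}=k-1$, so \ref{item:ii} fails because of volume. On the other hand:
\begin{equation*}
  \sum a_{j}^{-1}=n-1-\frac{1}{k}-\frac{1}{k-1}+\frac{1}{k-2}
\end{equation*}
tends to $n-1$. Given $c<n-1$, the unit balls therefore satisfy $1\ge c/\sum a_{j}^{-1}$ once $k$ is large.\hfill$\square$

\end{document}
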